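\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\fR{\mathbf{R}}
\newcommand\bL{\mathbb{L}}
\newcommand\cL{\mathcal{L}}
\newcommand\cC{\mathcal{C}}
\newcommand\cB{\mathcal{B}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[The porous medium equation]{Maximal $L_p$-regularity for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35K65, 35B65, 35B45, 76S05}
\keywords{Degenerate parabolic equations, porous medium equation, maximal $L_p$-regularity, second order derivatives}

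\begin{abstract}
We consider nonnegative solutions of
$$
u_t=\Delta u^m+f,\quad (t,x)\in(0,T)\times\fR^d;\qquad u(0,\cdot)=0,
$$
where $m>1$ and $f$ may change sign but is nonnegative on $\{u=0\}$. We prove the Calder\'on--Zygmund estimate
$$
\int_0^T\!\!\int_{\fR^d}\big(|u_t|^p+|(u^m)_{xx}|^p\big)\,dxdt\leq N(d,m,p)\int_0^T\!\!\int_{\fR^d}|f|^p\,dxdt .
$$
It carries no weight and holds across the free boundary, with no regularity assumption on $f$. If $m\geq3$, or $d=1$, or $p\leq2$, then for $p>1$ the estimate is true if and only if $(p-1)(m-2)<1$. If $m\leq1+d^{-1/2}$, it is true for every $p\in(1,\infty)$. For general initial data it holds with a power of $t$ as a weight.
\end{abstract}

\maketitle

\section{introduction}

The classical theory of parabolic equations with a nonnegative coefficient matrix shows that solutions keep the Sobolev regularity of their data, but it gives no gain of derivatives (see \cite{OR,GGK}). A gain of two derivatives was found by I.~Kim and K.-H.~Kim \cite{KK} for equations which degenerate in time. For
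\begin{equation}\label{linear}
v_t=\delta\Delta v+F,\qquad v(0,\cdot)=0,
\end{equation}
with a bounded measurable $\delta=\delta(t)\geq0$, their estimate reads
\begin{equation}\label{KK}
\iint|v_{xx}|^p\,\delta\,dxdt\leq N(d,p)\iint|F/\delta|^p\,\delta\,dxdt .
\end{equation}
See \cite{Ki} for extensions. The weight on the left cannot be dropped for a general $\delta(t)$. Dependence on $x$ is allowed in \cite{KK} when the oscillation of the coefficients in $x$ is small compared with $\delta(t)$. Some restriction is needed, since $L_p$-estimates can fail for a measurable $\delta(t,x)$ even if it is bounded away from zero (see \cite{Kr2} and also \cite{DL}).

In many applications the degeneracy is produced by the solution itself. The basic example is the porous medium equation
\begin{equation}\label{pme}
u_t=\Delta u^m+f,\qquad m>1 .
\end{equation}
Here $v=u^m$ solves (\ref{linear}) with $\delta=mu^{m-1}$ and $F=\delta f$. This coefficient vanishes on an unknown moving set, and near the boundary of that set its oscillation is as large as its size. The case $p=2$ of (\ref{KK}) is the usual energy estimate for (\ref{pme}), and it says little where $u$ is small. The natural question is whether (\ref{pme}) has maximal regularity: does $f\in L_p$ imply that $u_t$ and $\Delta u^m$ are separately in $L_p$?

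We recall what is known. For $f=0$, B\'enilan \cite{Be} obtained local integrability of $u_t$ with exponents larger than one. Solutions have $u_t\in L_1$ if $f$ has bounded variation in time \cite{BG}. For rough $f$, kinetic methods give fractional Sobolev estimates \cite{TT,Ge,GST}. These cover signed solutions and $L_1$ data. Their orders come arbitrarily close to one in $t$ for $u$, and to two in $x$ for powers of $u$, but do not reach these values. Higher integrability of first derivatives is proved in \cite{GS}, and Koch \cite{Ko} developed a singular integral theory near flat fronts. We know of no earlier estimate of $u_t$ or $(u^m)_{xx}$ by $\|f\|_{L_p}$ for general nonnegative solutions which covers all $m>1$.

In this article we prove, for nonnegative solutions with zero initial data,
\begin{equation}\label{intro est}
\|u_t\|_{L_p}+\|(u^m)_{xx}\|_{L_p}\leq N(d,m,p)\|f\|_{L_p}.
\end{equation}
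In the notation of (\ref{linear}), this is (\ref{KK}) with the measure $\delta\,dxdt$ replaced by $dxdt$. The estimate holds for
$$
\begin{array}{ll}
1<p<\dfrac{m-1}{m-2} & \text{if } m\geq3, \text{ or if } d=1 \text{ and } m>2,\\[2mm]
1<p\leq2 & \text{if } m<3,\\[1mm]
1<p<\infty & \text{if } m\leq1+d^{-1/2},
\end{array}
$$
and for some further exponents (Assumption \ref{exp as}). The first range is optimal (Example \ref{sharp}). We do not determine the optimal range when $d\geq2$ and $1+d^{-1/2}<m<3$, and we do not treat signed solutions.

Singular integrals cannot be applied to (\ref{pme}) near the free boundary. Moreover, two solutions which are close to each other need not have close second derivatives. We therefore replace $u$ by the solution of an obstacle problem, which has a bounded free term and \emph{coincides} with $u$ off a set of controlled measure. This is a nonlinear parabolic version of the decomposition used by Ouyang, Spector and Stockdale \cite{OSS} for the Riesz transform. The new function is analyzed by compactness, in the spirit of Caffarelli \cite{Ca}, on cylinders whose shape depends on the level, as in \cite{KL,AM}. The limits are solutions with $f=0$ defined for all times. For them the Aronson--B\'enilan inequality \cite{AB} gives $u_t\geq0$, and this leads to the sharp integrability of $u_t$. A separate argument shows that no large derivatives remain on the zero set of the limit.

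The results are stated in Section \ref{sec main}. Section \ref{sec proof1} derives Theorem \ref{main thm 1} from Theorem \ref{main thm 2}, which concerns solutions defined for all times and is proved independently in Section \ref{sec proof2}.

The following notation is used below.
\begin{itemize}
\item $u_x$ and $u_{xx}$ are the gradient and the Hessian in $x\in\fR^d$, and $|u_{xx}|$ is the Hilbert--Schmidt norm. Points of $\fR^{1+d}$ are written $z=(t,x)$.
\item $L_p=L_p(\fR^d)$ and $\bL_p(T)=L_p((0,T)\times\fR^d)$. We write $u\in W^{1,2}_r$ if $u,u_x,u_{xx},u_t$ belong to $L_r$.
\item $|A|$ is the Lebesgue measure of $A$, $B_r(x)$ is the open ball, $a\wedge b=\min(a,b)$, $a_\pm=\max(\pm a,0)$, and $\sgn0=0$.
\item For $u\geq0$ we put
$$
\cL u=u_t-\Delta u^m,\qquad E_u=|u_t|+|(u^m)_{xx}| .
$$
\item For $\lambda,\tau>0$ and $z=(t,x)$,
$$
Q^\lambda_\tau(z)=(t-\tau,t+\tau)\times B_r(x),\quad\text{where } r^2=\lambda^{m-1}\tau^m,\qquad Q_\tau=Q^1_\tau(0).
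$$
\item Unless stated otherwise, the constants $N$ depend only on $d$, $m$, and the exponents $p,q$ under consideration.
\end{itemize}

\section{Setting and main results}\label{sec main}

Fix $T\in(0,\infty)$ and $m>1$.

\begin{assumption}[$p$]\label{exp as}
We have $1<p<\infty$, and at least one of the following holds:
\begin{enumerate}[(a)]
\item $p\leq2$ and $(p-1)(m-2)<1$;
\item $(d-1)(m-1)^2<1$ and $(p-1)\big(m-1-\sqrt{1-(d-1)(m-1)^2}\,\big)<1$.
\end{enumerate}
\end{assumption}

\begin{remark}\label{exp rmk}
If $d=1$, then (b) is the condition $(p-1)(m-2)<1$. If $m\geq3$, that condition implies $p<2$ and hence (a). If $d(m-1)^2\leq1$, then (b) holds for all $p>1$.
\end{remark}

By a \emph{solution} of the problem
\begin{equation}\label{main eqn}
u_t=\Delta(|u|^{m-1}u)+f,\quad t\in(0,T);\qquad u(0,\cdot)=u_0,
\end{equation}
we mean the mild solution of the $L_1$-theory. We use the following classical facts. For (i) see \cite{Ba,BC} and \cite[Chapter 10]{Va}; for (ii) see \cite{Di,Sa}; for (iii) see \cite{AB,BCP,DK} and \cite[Chapters 9, 12, 13]{Va}.

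\begin{theorem}\label{classic}
(i) For $u_0\in L_1$ and $f\in\bL_1(T)$, problem (\ref{main eqn}) has a unique solution $u\in C([0,T];L_1)$, and $\|u(t)\|_{L_p}\leq\|u_0\|_{L_p}+\int_0^t\|f(s)\|_{L_p}ds$ for $1\leq p\leq\infty$. If $\bar u$ corresponds to the data $\bar u_0,\bar f$, then
\begin{equation}\label{contraction}
\|u(t)-\bar u(t)\|_{L_1}\leq\|u_0-\bar u_0\|_{L_1}+\int_0^t\!\!\int\big[(f-\bar f)\sgn(u-\bar u)+|f-\bar f|1_{u=\bar u}\big]dxds .
\end{equation}
If the data are also bounded, then $u$ is the only bounded distributional solution in $L_\infty((0,T);L_1)$ which takes the value $u_0$ in $L_1$.

(ii) Weak solutions of (\ref{pme}) in an open set $G$ with $0\leq u\leq H$ and $|f|\leq H$ have, on each compact subset of $G$, a modulus of continuity depending only on $d,m,H$ and the distance to $\partial G$.

(iii) Let $U\geq0$ be a continuous distributional solution of $U_t=\Delta U^m$ in $(t_0,\infty)\times\fR^d$. Then $U$ is smooth in $\{U>0\}$, and on every bounded cylinder compactly contained in its domain it is a uniform limit of smooth positive solutions. The pressure $P=\frac m{m-1}U^{m-1}$ satisfies $\Delta P\geq-N(d,m)/(t-t_0)$.
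\end{theorem}

\begin{assumption}\label{sign as}
The solution $u$ is nonnegative, and $f\geq0$ a.e.\ on $\{u=0\}$.
\end{assumption}

\begin{remark}
Assumption \ref{sign as} holds whenever $u_0\geq0$ and $f\geq0$. It also holds for nonnegative solutions with a reaction term $f=F(t,x,u)$ such that $F(t,x,0)\geq0$. Its second part is necessary for the conclusion of the next theorem, because Sobolev derivatives of a function vanish a.e.\ on its zero set.
\end{remark}

Our main result is the following.

\begin{theorem}\label{main thm 1}
Let Assumption \ref{exp as}$(p)$ hold, $f\in\bL_1(T)\cap\bL_p(T)$, and $u_0=0$. Suppose that the solution $u$ of (\ref{main eqn}) satisfies Assumption \ref{sign as}. Then $u_t$ and $(u^m)_{xx}$ belong to $\bL_p(T)$, the equation holds almost everywhere, and
\begin{equation}\label{main est}
\|u_t\|_{\bL_p(T)}+\|(u^m)_{xx}\|_{\bL_p(T)}\leq N(d,m,p)\|f\|_{\bL_p(T)} .
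\end{equation}
\end{theorem}

A change of time extends this to general initial data.

\begin{corollary}\label{cor initial}
Let Assumptions \ref{exp as}$(p)$ and \ref{sign as} hold, $f\in\bL_1(T)\cap\bL_p(T)$, and $u_0\in L_1\cap L_p$. Then
$$
\int_0^Tt^{p-1+1/m}\|E_u(t)\|^p_{L_p}dt\leq N(d,m,p)\int_0^Tt^{-1+1/m}\big(\|u(t)\|_{L_p}^p+t^p\|f(t)\|_{L_p}^p\big)dt<\infty .
$$
\end{corollary}

\begin{proof}
Put
\begin{equation}\label{time change}
\tau=mt^{1/m},\qquad w(\tau,x)=t^{1/m}u(t,x).
\end{equation}
Then $w^m=tu^m$, $w(0,\cdot)=0$, and $w_\tau=tu_t+u/m=\Delta w^m+tf+u/m$. For bounded data this is a computation with distributions, and the general case follows from (\ref{contraction}). Assumption \ref{sign as} holds for $w$. Apply Theorem \ref{main thm 1} to $w$ and use $d\tau=t^{-1+1/m}dt$.
\end{proof}

\begin{example}[Optimality of the exponent]\label{sharp}
Let $m>2$, and take the Barenblatt solution
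$$
\cB(t,x)=(t+1)^{-\alpha}\big(1-k|x|^2(t+1)^{-2\alpha/d}\big)_+^{1/(m-1)},
$$
where $\alpha=d/(d(m-1)+2)$ and $k=\alpha(m-1)/(2md)$. Define $w$ by (\ref{time change}) with $u=\cB$. Then $w$ has zero initial data, and its free term $\cB/m$ is nonnegative, bounded and compactly supported in $x$. On the other hand $\Delta w^m=t\cB_t$. Inside the support and near its boundary, $\cB_t$ is comparable to the distance to the boundary raised to the power $-(m-2)/(m-1)$. Hence $\Delta w^m\notin\bL_p$ if $p\geq(m-1)/(m-2)$, that is, if $(p-1)(m-2)\geq1$.
\end{example}

Together with Remark \ref{exp rmk}, this gives a complete answer in three regimes.

\begin{corollary}
Let $1<p<\infty$, and suppose that $m\geq3$, or $d=1$, or $p\leq2$. Then the conclusion of Theorem \ref{main thm 1} holds for all $u$ and $f$ as in that theorem if and only if $(p-1)(m-2)<1$.
\end{corollary}

The range of exponents in Theorem \ref{main thm 1} comes from our second result.

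\begin{theorem}\label{main thm 2}
Let $U\geq0$ be a continuous distributional solution of $U_t=\Delta U^m$ in $\fR^{1+d}$ such that $\sup_{Q_\theta}U\leq\theta$ for all $\theta\geq1$. Put $P=\frac m{m-1}U^{m-1}$.

(i) $U$ is nondecreasing in $t$, and $P_t\geq|P_x|^2$ in $\{U>0\}$. If $U(t_0,x_0)=0$, then
\begin{equation}\label{hopf}
P(t,x)\leq\frac{|x-x_0|^2}{4(t_0-t)},\qquad t<t_0,\ x\in\fR^d .
\end{equation}

(ii) If Assumption \ref{exp as}$(q)$ holds, then $\int_{Q_{20}}E_U^q\,dz\leq N_0(d,m,q)$.
\end{theorem}

\begin{remark}
The proof in Section \ref{sec proof1} shows that whenever the bound in (ii) is true for some $q$, estimate (\ref{main est}) holds for all $p\in(1,q)$. Thus any improvement of (ii) in the cases left open improves Theorem \ref{main thm 1}. The focusing solutions of \cite{AG} suggest that the optimal range in those cases depends on $d$.
\end{remark}

\section{Proof of Theorem \ref{main thm 1}}\label{sec proof1}

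We call $u$ \emph{regular} in an open set $G\subset\fR^{1+d}$ if it is positive and continuous, $u\in W^{1,2}_{r,loc}(G)$ for all $r<\infty$, and $\cL u$ is bounded. For such $u$, the function $v=u^m$ satisfies
\begin{equation}\label{v eqn}
v_t=\delta\Delta v+\delta\cL u,\qquad\delta=mu^{m-1}.
\end{equation}

We need the interior estimate of the linear theory (see \cite{LSU,Kr1}). Let $v_t=\delta\Delta v+F$ in a bounded cylinder $Q$, where $\delta$ is uniformly continuous and lies between two positive constants. Then for $Q'\Subset Q$ and $r\in(1,\infty)$,
\begin{equation}\label{interior}
\|v\|_{W^{1,2}_r(Q')}\leq N\big(\|F\|_{L_r(Q)}+\|v\|_{L_1(Q)}\big),
\end{equation}
where $N$ depends on $d,r,Q,Q'$, the two constants, and the modulus of continuity of $\delta$.

Given $z=(t,x)$ and $\lambda,\tau>0$, put $r^2=\lambda^{m-1}\tau^m$ and
\begin{equation}\label{scaling}
\hat u(s,y)=(\lambda\tau)^{-1}u(t+\tau s,x+ry).
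\end{equation}
We call $\hat u$ the \emph{rescaling} of $u$ on $Q^\lambda_\tau(z)$. Under this change of variables $Q^\lambda_{\theta\tau}(z)$ becomes $Q_\theta$, $\cL\hat u=\lambda^{-1}\cL u$, and $E_{\hat u}=\lambda^{-1}E_u$.

If $Q^\lambda_\tau(z)$ meets $Q^\lambda_{\tau'}(z')$ and $\tau'\leq2\tau$, then $Q^\lambda_{\tau'}(z')\subset Q^\lambda_{20\tau}(z)$. Hence Vitali's lemma applies. Any family of such cylinders with the same $\lambda$ and bounded $\tau$ has a countable disjoint subfamily $Q^\lambda_{\tau_i}(z_i)$ such that the cylinders $Q^\lambda_{20\tau_i}(z_i)$ cover its union.

We begin with the truncation of the free term.

\begin{lemma}\label{lem obstacle}
Let $w$ be regular in $\fR^{1+d}$, $0<h\leq w\leq H$, $w=h$ for $t\leq0$, and $g:=\cL w\in L_1(\fR^{1+d})$. For each $\mu>0$ there is a function $\tilde w$, regular in $\fR^{1+d}$, such that $h\leq\tilde w\leq H$, $|\cL\tilde w|\leq\mu$, and the set $\Omega=\{\tilde w\neq w\}$ satisfies
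\begin{equation}\label{omega}
|\Omega|\leq\frac2\mu\int_{|g|>\mu/2}|g|\,dz .
\end{equation}
Moreover $E_{\tilde w}=E_w$ a.e.\ outside $\Omega$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a smooth odd nondecreasing function with $\zeta=1$ on $[1,\infty)$. For $n\geq1$ solve
$$
\cL w_n=\mu\,\zeta\big(n(w-w_n)\big),\qquad w_n=h\ \text{ for }t\leq0 .
$$
The constants $h$ and $H$ are a subsolution and a supersolution. Thus the problem is uniformly parabolic and has a solution with $h\leq w_n\leq H$. By Theorem \ref{classic}(ii) and (\ref{interior}), a subsequence converges locally uniformly, and weakly in each $W^{1,2}_{r,loc}$, to a regular function $\tilde w$. Clearly $|\cL\tilde w|\leq\mu$, and $\cL\tilde w=\mu\sgn(w-\tilde w)$ a.e.\ in the open set $\Omega$.

Kato's inequality gives
$$
\partial_t|w-\tilde w|-\Delta|w^m-\tilde w^m|\leq(g-\cL\tilde w)\sgn(w-\tilde w)\leq(|g|-\mu)1_\Omega .
$$
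Let $\kappa\in(0,1)$, $A=(d+1)mH^{m-1}$, and $\psi=\exp(-A\kappa t-\kappa\sqrt{1+|x|^2})$. We have $|\Delta\psi|\leq(d+1)\kappa\psi$ and $|w^m-\tilde w^m|\leq mH^{m-1}|w-\tilde w|$, and $w=\tilde w$ for $t\leq0$. Therefore the left-hand side, tested against $\psi$, is nonnegative. Letting $\kappa\to0$ we obtain $\mu|\Omega|\leq\int_\Omega|g|\,dz$. In particular $|\Omega|<\infty$, and (\ref{omega}) follows by splitting the integral at $|g|=\mu/2$.

The last assertion holds because the derivatives of $w-\tilde w$ and $w^m-\tilde w^m$ vanish a.e.\ on the zero set of these functions.
\end{proof}

In the next five lemmas $q$ is a fixed exponent satisfying Assumption \ref{exp as}$(q)$. The first of them deals with nondegenerate cylinders.

\begin{lemma}\label{lem nondeg}
Let $u$ be regular in $Q_1$, $3/4\leq u\leq1$, and $|\cL u|\leq1$. Then
$$
\int_{Q_{1/4}}E_u^q\,dz\leq N\int_{Q_1}(E_u\wedge1)^q\,dz .
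$$
\end{lemma}

\begin{proof}
By Theorem \ref{classic}(ii), the coefficient in (\ref{v eqn}) has a fixed modulus of continuity in $Q_{3/4}$. Hence (\ref{interior}) gives $\|E_u\|_{L_{q'}(Q_{1/2})}\leq N$, where $q'=q/(q-1)$. By H\"older's inequality,
\begin{align*}
\|E_u\|_{L_1(Q_{1/2})}&\leq N\|E_u\wedge1\|_{L_q(Q_1)}+\|E_u\|_{L_{q'}(Q_{1/2})}\,|\{E_u>1\}\cap Q_1|^{1/q}\\
&\leq N\|E_u\wedge1\|_{L_q(Q_1)} .
\end{align*}
By Poincar\'e's inequality, there is an affine function $\ell(x)$ with $\|v-\ell\|_{L_1(Q_{1/2})}\leq N\|E_u\|_{L_1(Q_{1/2})}$. The function $v-\ell$ satisfies (\ref{v eqn}) with the same coefficient and free term. Apply (\ref{interior}) to it in $Q_{1/4}\Subset Q_{1/2}$, and use $|\cL u|\leq\sqrt d\,(E_u\wedge1)$.
\end{proof}

For $0<\varepsilon\leq1/100$, let $\cC(\varepsilon)$ be the set of functions $u$, regular in $Q_{1/\varepsilon}$, such that
$$
|\cL u|\leq\varepsilon,\qquad\sup_{Q_\theta}u\leq\theta\quad\text{for }1\leq\theta\leq1/\varepsilon .
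$$
After restriction, $\cC(\varepsilon)\subset\cC(\varepsilon')$ for $\varepsilon\leq\varepsilon'$.

\begin{lemma}\label{lem compact}
Let $u_n\in\cC(\varepsilon_n)$ and $\varepsilon_n\to0$. Along a subsequence, $u_n$ converges locally uniformly to a function $U$ as in Theorem \ref{main thm 2}, and $E_{u_n}\to E_U$ in $L_{2,loc}(\{U>0\})$.
\end{lemma}

\begin{proof}
The first assertion follows from Theorem \ref{classic}(ii). Put $v_n=u_n^m$, $V=U^m$, $\delta_n=mu_n^{m-1}$, and $\delta=mU^{m-1}$. In $\{U>0\}$,
$$
(v_n-V)_t-\delta_n\Delta(v_n-V)=\delta_n\cL u_n+(\delta_n-\delta)\Delta V .
$$
On compact subsets of $\{U>0\}$ the right-hand side tends to zero uniformly, and the $\delta_n$ are equicontinuous and bounded away from zero. The second assertion now follows from (\ref{interior}).
\end{proof}

\begin{lemma}\label{lem osc}
There are $\varepsilon_0\in(0,1/100]$ and $\gamma\in(0,1)$, depending only on $d$ and $m$, such that if $u\in\cC(\varepsilon_0)$ and $\osc_{Q_1}u\geq1/4$, then
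$$
|\{\gamma<E_u<1/\gamma\}\cap Q_1|\geq\gamma|Q_1| .
$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u_n$ with $\varepsilon_0=\gamma=1/n$. Their limit $U$ from Lemma \ref{lem compact} is not constant in $Q_1$. Suppose that $U_t=0$ in $Q_1\cap\{U>0\}$. Then $P_t\geq|P_x|^2$ shows that $U$ is locally constant there, and by continuity it is constant in $Q_1$, which is false. Thus $E_U$ lies between two positive constants in some ball contained in $Q_1\cap\{U>0\}$. Since $E_{u_n}\to E_U$ in measure in this ball, we get a contradiction.
\end{proof}

The next lemma separates the nondegenerate part of a solution from the rest.

\begin{lemma}\label{lem cover}
Let $\lambda,\tau_0>0$ and $\varepsilon\leq\varepsilon_0$. Let $u$ be regular in $G$ with $|\cL u|\leq\varepsilon\lambda$, and let $K\subset G$. Suppose that for every $z\in K$ we have $Q^\lambda_{\tau_0}(z)\subset G$ and
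\begin{equation}\label{top}
\sup_{Q^\lambda_\tau(z)}u<\lambda\tau\quad\text{for }\varepsilon\tau_0\leq\tau\leq\tau_0 .
\end{equation}
Then there are an open set $A\subset G$ and countably many cylinders $Q^\lambda_{\tau_i}(z_i)$ such that $K\subset A\cup\bigcup_iQ^\lambda_{20\tau_i}(z_i)$, the rescaling of $u$ on each $Q^\lambda_{\tau_i}(z_i)$ belongs to $\cC(\varepsilon)$, and
\begin{align}
\int_A(E_u/\lambda)^q\,dz&\leq N\int_G\big((E_u/\lambda)\wedge1\big)^q\,dz,\label{cover 1}\\
\sum_i|Q^\lambda_{20\tau_i}(z_i)|&\leq N\,|\{\gamma\lambda<E_u<\lambda/\gamma\}\cap G| .\label{cover 2}
\end{align}
The constant $N$ does not depend on $\varepsilon,\lambda,\tau_0$.
\end{lemma}

\begin{proof}
For $z\in K$ put
$$
\tau(z)=\sup\Big\{\tau\leq\tau_0:\ \sup_{Q^\lambda_\tau(z)}u\geq\lambda\tau\Big\},\qquad Q(z)=Q^\lambda_{\tau(z)}(z).
$$
Since $u(z)>0$ and (\ref{top}) holds, we have $0<\tau(z)\leq\varepsilon\tau_0$. By continuity, $\sup_{Q(z)}u=\lambda\tau(z)$. Hence the rescaling of $u$ on $Q(z)$ belongs to $\cC(\varepsilon)$ and has supremum $1$ in $Q_1$. Let $K_1$ be the set of $z\in K$ for which its oscillation in $Q_1$ is at least $1/4$, and put $K_2=K\setminus K_1$.

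Apply Vitali's lemma to the cylinders $Q(z)$, $z\in K_1$, and call the selected ones $Q^\lambda_{\tau_i}(z_i)$. They are disjoint, so Lemma \ref{lem osc} gives (\ref{cover 2}).

For $z\in K_2$ we have
\begin{equation}\label{flat}
\tfrac34\lambda\tau(z)\leq u\leq\lambda\tau(z)\quad\text{in }Q(z).
\end{equation}
Choose $z'_j\in K_2$ so that the cylinders $Q^\lambda_{\tau(z'_j)/80}(z'_j)$ are disjoint and
$$
K_2\subset A:=\bigcup_jQ^\lambda_{\tau(z'_j)/4}(z'_j).
$$
By (\ref{flat}), the numbers $\tau(z'_j)$ of all the cylinders $Q(z'_j)$ containing a given point differ by a factor of at most $4/3$. Comparing volumes, we see that the $Q(z'_j)$ have bounded overlap. Now apply Lemma \ref{lem nondeg} to the rescaling on each $Q(z'_j)$ and sum over $j$ to get (\ref{cover 1}).
\end{proof}

We now transfer the bound of Theorem \ref{main thm 2}(ii) to functions in $\cC(\varepsilon)$. Lemma \ref{lem compact} says nothing about derivatives on the zero set of the limit, and this set is the main issue.

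\begin{lemma}\label{lem decay}
For each $M\geq1$ there is $\varepsilon=\varepsilon(d,m,q,M)\leq\varepsilon_0$ such that for all $u\in\cC(\varepsilon)$,
$$
|\{E_u>M\}\cap Q_{20}|\leq(N_0+1)M^{-q}.
$$
\end{lemma}

\begin{proof}
Suppose that $u_n\in\cC(\varepsilon_n)$ violate this inequality, where $\varepsilon_n\to0$. Let $U$ be the limit from Lemma \ref{lem compact}, and write $E_n=E_{u_n}$. Convergence in measure and Theorem \ref{main thm 2}(ii) give
$$
\limsup_{n\to\infty}|\{E_n>M\}\cap\{U>0\}\cap Q_{20}|\leq|\{E_U\geq M\}\cap Q_{20}|\leq N_0M^{-q}.
$$
For $s\in(0,1)$ put
$$
K_s=\{(t,x)\in Q_{20}:\ U(t+2s,x)=0\}.
$$
Since $U$ is nondecreasing in $t$, the sets $K_s$ increase as $s\downarrow0$. They exhaust $\{U=0\}\cap Q_{20}$ up to a set which meets each line $x=\text{const}$ in at most one point and so has measure zero. To reach a contradiction it therefore suffices to prove that, for each fixed $s$,
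\begin{equation}\label{zero set}
\lim_{n\to\infty}|\{E_n>1\}\cap K_s|=0 .
\end{equation}

Let $\lambda\in(0,1]$, $z=(t,x)\in K_s$, and $\tau\leq s$. Then $Q^\lambda_\tau(z)\subset Q_{80}$. By (\ref{hopf}) with $(t_0,x_0)=(t+2s,x)$, in $Q^\lambda_\tau(z)$ we have
$$
U^{m-1}\leq P\leq\frac{\lambda^{m-1}\tau^m}{4s}\leq\frac{(\lambda\tau)^{m-1}}4 .
$$
Recall that $u_n\to U$ uniformly in $Q_{80}$. Thus for fixed $\lambda$ and all large $n$, Lemma \ref{lem cover} applies to $u_n$ with $G=Q_{80}$, $K=K_s$, $\tau_0=s$, and $\varepsilon=\varepsilon_0$. By (\ref{cover 1}) and Chebyshev's inequality, $|\{E_n>1\}\cap A|\leq N\lambda^q$. Together with (\ref{cover 2}), this gives
$$
|\{E_n>1\}\cap K_s|\leq N\lambda^q+N|\{\gamma\lambda<E_n<\lambda/\gamma\}\cap Q_{80}| .
$$
Fix an integer $J\geq1$ and take $\lambda=\gamma^{2j}$, $j=J+1,\dots,2J$. The corresponding sets on the right are disjoint. Averaging over $j$, we obtain
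$$
\limsup_{n\to\infty}|\{E_n>1\}\cap K_s|\leq N\gamma^{2Jq}+N/J .
$$
Letting $J\to\infty$ proves (\ref{zero set}).
\end{proof}

Here is the a priori estimate.

\begin{lemma}\label{lem apriori}
Let Assumption \ref{exp as}$(p)$ hold. Let $w$ be regular in $\fR^{1+d}$, $0<h\leq w\leq H$, and $w=h$ for $t\leq0$. If $g=\cL w$ has compact support, then
$$
\|E_w\|_{L_p(\fR^{1+d})}\leq N(d,m,p)\|g\|_{L_p(\fR^{1+d})} .
$$
\end{lemma}

\begin{proof}
{\bf Step 1}. We check that the left-hand side is finite. Put $v=w^m$. The coefficient $\delta$ in (\ref{v eqn}) is uniformly continuous and lies between two positive constants. By the linear theory, $v-h^m\in W^{1,2}_r((0,S)\times\fR^d)$ for all $S<\infty$ and $r\in(1,\infty)$.

Next, $w-h$ solves the uniformly parabolic equation $(w-h)_t=\operatorname{div}(\delta(w-h)_x)+g$. By Nash's $L_1$--$L_\infty$ estimate, $w\to h$ uniformly as $t\to\infty$. So for large $t$ we have $g=0$, and $\delta$ is as close to a constant as we wish. The $L_p$-estimate for the heat equation, whose constant does not depend on the time interval, then shows that $E_w\in L_p(\fR^{1+d})$.

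\smallskip
{\bf Step 2}. Suppose that (b) holds, or that (a) holds with $p<2$. Then we can fix $q>p$ satisfying Assumption \ref{exp as}$(q)$. Let $M\geq1$, and take $\varepsilon$ from Lemma \ref{lem decay}. For $\lambda>0$, let $\tilde w$ and $\Omega_\lambda$ be given by Lemma \ref{lem obstacle} with $\mu=\varepsilon\lambda$.

Lemma \ref{lem cover} applies to $\tilde w$ with $G=K=\fR^{1+d}$ and any $\tau_0>H/(\varepsilon\lambda)$. We use Chebyshev's inequality in $A$ and Lemma \ref{lem decay} in each $Q^\lambda_{20\tau_i}(z_i)$. By (\ref{cover 1}) and (\ref{cover 2}),
\begin{align*}
|\{E_{\tilde w}>M\lambda\}|&\leq M^{-q}\int_A(E_{\tilde w}/\lambda)^q\,dz+NM^{-q}\sum_i|Q^\lambda_{20\tau_i}(z_i)|\\
&\leq N_1M^{-q}\int\big((E_{\tilde w}/\lambda)\wedge1\big)^q\,dz,
\end{align*}
where $N_1=N_1(d,m,q)$ is independent of $M$. Since $E_{\tilde w}=E_w$ a.e.\ outside $\Omega_\lambda$,
$$
|\{E_w>M\lambda\}|\leq N_1M^{-q}\int\big((E_w/\lambda)\wedge1\big)^q\,dz+(N_1+1)|\Omega_\lambda| .
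$$
Multiply by $p\lambda^{p-1}$, integrate over $\lambda>0$, and use (\ref{omega}). With norms taken in $L_p(\fR^{1+d})$, the result is
$$
M^{-p}\|E_w\|^p\leq\frac{qN_1}{q-p}M^{-q}\|E_w\|^p+(N_1+1)\frac p{p-1}\Big(\frac2\varepsilon\Big)^p\|g\|^p .
$$
Choose $M$ so that $qN_1M^{p-q}\leq(q-p)/2$. By Step 1, the first term on the right can be absorbed.

\smallskip
{\bf Step 3}. It remains to consider $p=2$ and $m<3$. Put $Y=|v_x|^2/v$ and $\nu=1-1/m$. The integrations by parts below are justified by Step 1. From $\int\operatorname{div}(Yv_x)\,dx=0$ we get
$$
\int Y^2dx=\int\Big(Y\Delta v+\frac{2\,v_{xx}v_x\cdot v_x}v\Big)dx .
$$
Since $\|v_{xx}\|_{L_2}=\|\Delta v\|_{L_2}$, it follows that $\|Y\|_{L_2}\leq3\|\Delta v\|_{L_2}$ (cf.\ \cite{LV}). Using $v^{-\nu}v_t=mw_t$, we also have
$$
0\leq\int v^{-\nu}|v_x|^2(S,x)\,dx=-m\int_0^S\!\!\int w_t\,(2\Delta v-\nu Y)\,dxdt .
$$
Substituting $w_t=\Delta v+g$ gives $(2-3\nu)\|\Delta v\|_{\bL_2(S)}\leq(2+3\nu)\|g\|_{\bL_2(S)}$. As $2-3\nu=(3-m)/m>0$ and $S$ is arbitrary, the estimate follows.
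\end{proof}

We can now prove the theorem. Take $f^n\in C_c^\infty((0,T)\times\fR^d)$ converging to $f$ in $\bL_1(T)\cap\bL_p(T)$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $h\in(0,1)$ solve
$$
\cL w=f^n_+-f^n_-\,\chi(w/h),\qquad w=h\ \text{ for }t\leq0 .
$$
By the maximum principle, $h\leq w\leq h+T\sup|f^n|$. Thus $w$ is regular, and $|\cL w|\leq|f^n|$. Lemma \ref{lem apriori} gives $\|E_w\|_{\bL_p(T)}\leq N\|f^n\|_{\bL_p(T)}$. Also $\|w(t)-h\|_{L_1}\leq\|f^n\|_{\bL_1(t)}$.

Let $h\to0$. By Theorem \ref{classic}(ii), a subsequence converges locally uniformly to a bounded function $w^n\geq0$. It satisfies $\cL w^n=g^n$ in the sense of distributions, where
$$
f^n\leq g^n\leq f^n_+,\qquad g^n=f^n\ \text{ a.e.\ on }\{w^n>0\}.
$$
By Theorem \ref{classic}(i), $w^n$ is the solution of (\ref{main eqn}) with the data $(0,g^n)$. By weak lower semicontinuity,
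\begin{equation}\label{wn}
\|E_{w^n}\|_{\bL_p(T)}\leq N\|f^n\|_{\bL_p(T)} .
\end{equation}

Apply (\ref{contraction}) to $u$ and $w^n$. We claim that the integrand is at most $|f-f^n|$. This is clear on $\{w^n>0\}$. On $\{w^n=0<u\}$ it equals $f-g^n\leq f-f^n$. On $\{w^n=u=0\}$ it equals $|f-g^n|$; there $f\geq0$ by Assumption \ref{sign as} and $f^n\leq g^n\leq f^n_+$, so the claim holds again. Hence $w^n\to u$ in $C([0,T];L_1)$.

For a ball $B$ and $v\geq0$ we have
$$
\|v\|_{L_p(B)}\leq N_B\|v_{xx}\|_{L_p(B)}+N_B\|v^{1/m}\|^m_{L_1(B)} .
$$
This follows from Poincar\'e's inequality and the equivalence of quasi-norms on the space of affine functions. So $(w^n)^m$ is bounded in $L_p((0,T)\times B)$ and converges weakly there to $u^m$. Passing to the limit in (\ref{wn}) gives (\ref{main est}). Finally, $g^n=f^n$ a.e.\ on $\{w^n>0\}$, while a.e.\ on $\{w^n=0\}$ we have $g^n=\cL w^n=0$. The functions $(g^n-f^n)$ are nonnegative, and
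$$
\iint_{(0,T)\times\fR^d}(g^n-f^n)\,dz=\int w^n(T,x)\,dx-\iint_{(0,T)\times\fR^d}f^n\,dz\to0
$$
by the mass balance for $w^n$ and for $u$. Thus $g^n\to f$ in $\bL_1(T)$, and $u_t=\Delta u^m+f$ a.e. \qed

\section{Proof of Theorem \ref{main thm 2}}\label{sec proof2}

Letting $t_0\to-\infty$ in Theorem \ref{classic}(iii), we find that in $\{U>0\}$
\begin{equation}\label{pressure}
\Delta P\geq0,\qquad P_t=(m-1)P\Delta P+|P_x|^2\geq|P_x|^2 .
\end{equation}
Since $U$ is continuous, it is nondecreasing in $t$. Along a line $s\mapsto(t+s,x+s\xi)$, and as long as $P>0$, the derivative of $P$ is at least $|P_x|^2+\xi\cdot P_x\geq-|\xi|^2/4$. Taking $\xi=(x_0-x)/(t_0-t)$ gives (\ref{hopf}). This proves (i).

For each $x$, the function $U(\cdot,x)$ is continuous, nondecreasing, and smooth where it is positive. So it is locally absolutely continuous, and $U_t=U_t1_{U>0}$. Integrating in $t$, for every $\theta>0$ we get
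\begin{equation}\label{L1}
\int_{Q_{80}\cap\{U>0\}}\big(U^{\theta-1}U_t+P^{\theta-1}P_t\big)\,dz\leq N(d,m,\theta).
\end{equation}
To prove (ii) it is enough to show that
\begin{equation}\label{goal}
\int_{Q_{40}}U_t^q\,dz\leq N .
\end{equation}
Indeed, $\Delta U^m=U_t$ for a.e.\ $t$, and the interior $L_q$-estimate for the Laplacian then bounds $(U^m)_{xx}$ in $L_q(Q_{20})$.

The next lemma is used under condition (a). Related integral estimates of the pressure appear in \cite{Be,DP}.

\begin{lemma}\label{lem L2}
For every $\theta>0$,
$$
\int_{Q_{40}\cap\{U>0\}}P^{\theta-1}P_t^2\,dz\leq N(d,m,\theta).
$$
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(Q_{80})$ with $0\leq\eta\leq1$ and $\eta=1$ in $Q_{40}$. Let $\chi$ be as in the last part of Section \ref{sec proof1}, and put $\phi(P)=P^\theta\chi(P/h)$ for $h>0$. Then $P\phi'\geq\theta\phi$, and $\phi(P)\eta$ has compact support in $\{U>0\}$. We expand $\int\partial_t(\phi|P_x|^2\eta^2)\,dz=0$ and integrate by parts in $x$ to obtain
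$$
\int P_t\big(2\phi\Delta P+\phi'|P_x|^2\big)\eta^2\,dz=\int\phi|P_x|^2(\eta^2)_t\,dz-4\int\phi P_t\,\eta\,P_x\cdot\eta_x\,dz .
$$
By (\ref{pressure}), the left-hand side is at least $c\int\phi P^{-1}P_t^2\eta^2dz$, where $c=\theta\wedge\frac2{m-1}$. Since $P$ is bounded in $Q_{80}$, Young's inequality shows that the right-hand side is at most
$$
\frac c2\int\phi P^{-1}P_t^2\eta^2\,dz+N\int_{Q_{80}}\phi|P_x|^2\,dz .
$$
The last integral is bounded by (\ref{L1}), because $\phi|P_x|^2\leq P^\theta P_t$. It remains to let $h\to0$.
\end{proof}

The next lemma is used under condition (b). Its first step is the Bernstein computation of Aronson \cite{Ar} and B\'enilan \cite{Be2}, which we include in the local form that we need.

\begin{lemma}\label{lem bernstein}
Let $\beta\in(m-1,m)$ satisfy
\begin{equation}\label{beta}
(d-1)(m-1)^2<4(m-\beta)(\beta-m+1).
\end{equation}
Then $U_t\leq N(d,m,\beta)\,U^{m-2\beta}$ in $Q_{40}\cap\{U>0\}$.
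\end{lemma}

\begin{proof}
{\bf Step 1}. We show that $|(U^\beta)_x|\leq N$ in $Q_{80}$. By Theorem \ref{classic}(iii), it suffices to do this for a smooth positive solution which is bounded by $161$ in $Q_{160}$. Put
$$
\psi=U^\beta,\qquad Z=|\psi_x|^2,\qquad a=(m-1)/\beta<1,\qquad b=m/\beta-1 .
$$
Then $\psi_t=m\psi^a(\Delta\psi+bZ/\psi)$, and therefore
$$
\frac{Z_t}{m\psi^a}=\Delta Z-2|\psi_{xx}|^2+2a\frac Z\psi\Delta\psi+2b(a-1)\frac{Z^2}{\psi^2}+2b\frac{\psi_x\cdot Z_x}\psi .
$$
Where $Z>0$, the second derivative of $\psi$ in the direction of $\psi_x$ equals $\psi_x\cdot Z_x/(2Z)$. Let $R$ be the remaining part of $\Delta\psi$. Since $R^2\leq(d-1)|\psi_{xx}|^2$,
$$
-2|\psi_{xx}|^2+2a\frac Z\psi R\leq\frac{a^2(d-1)}2\frac{Z^2}{\psi^2}.
$$
Thus
$$
\frac{Z_t}{m\psi^a}\leq\Delta Z+(a+2b)\frac{\psi_x\cdot Z_x}\psi-2\mu\frac{Z^2}{\psi^2},\qquad\mu:=b(1-a)-\frac{a^2(d-1)}4,
$$
and $\mu>0$ by (\ref{beta}).

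Take $\eta\in C_c^\infty(Q_{160})$ with $0\leq\eta\leq1$ and $\eta=1$ in $Q_{80}$. At a positive maximum of $\eta^2Z$ we have $|Z_x|+|Z_t|\leq NZ/\eta$ and $\Delta Z\leq NZ/\eta^2$. Multiplying the differential inequality by $\eta^2\psi^2/Z$, we get at that point
$$
2\mu\,\eta^2Z\leq N\big(\psi^2+\psi\,\eta\sqrt Z+\psi^{2-a}\big).
$$
Hence $\eta^2Z\leq N$.

\smallskip
{\bf Step 2}. Let $(t_0,x_0)\in Q_{40}$ and $k=U(t_0,x_0)>0$. For $c>0$ put $r=ck^\beta$ and
$$
V(s,y)=k^{-1}U(t_0+k^{1-m}r^2s,\,x_0+ry),\qquad(s,y)\in(-1,1)\times B_1(0).
$$
Note that $k\leq40$ and $2\beta+1-m>0$. So if $c=c(d,m,\beta)$ is small, only values of $U$ in $Q_{80}$ are involved. We have $V_s=\Delta V^m$, $V(0,0)=1$, and $|(V^\beta)_y|\leq Nc$.

Fix a probability density $\rho\in C_c^\infty(B_1(0))$ and let $I(s)=\int V(s,y)\rho(y)\,dy$. By making $c$ smaller we ensure that $3/4\leq I(0)\leq5/4$, and that $1/4\leq V(s,\cdot)\leq4$ whenever $1/2\leq I(s)\leq2$. For such $s$,
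$$
|I'(s)|=\Big|\int V^m\Delta\rho\,dy\Big|\leq N .
$$
Consequently $1/4\leq V\leq4$ in $(-s_0,s_0)\times B_1(0)$, where $s_0=s_0(d,m)>0$. The equation is uniformly parabolic there, and the interior H\"older and Schauder estimates give $|V_s(0,0)|\leq N$. This means that $U_t(t_0,x_0)\leq Nk^mr^{-2}=Nk^{m-2\beta}$.
\end{proof}

We now prove (\ref{goal}). Suppose first that $q$ satisfies (a). Then $q(m-2)/(m-1)<1$, so we can choose $\theta>0$ with $\theta-1\leq-q(m-2)/(m-1)$. In $\{U>0\}$, $U_t$ is a constant multiple of $P^{-(m-2)/(m-1)}P_t$. Since $1<q\leq2$ and $P$ is bounded in $Q_{40}$,
$$
U_t^q\leq NP^{\theta-1}(P_t+P_t^2)\quad\text{in }Q_{40}\cap\{U>0\}.
$$
Thus (\ref{goal}) follows from (\ref{L1}) and Lemma \ref{lem L2}.

Suppose next that $q$ satisfies (b). Choose $y\geq0$ with $4y^2<1-(d-1)(m-1)^2$ and $(q-1)(m-1-2y)<1$. Then $\beta=m-\frac12-y$ lies in $(m-1,m)$ and satisfies (\ref{beta}), and $2\beta-m=m-1-2y$. By Lemma \ref{lem bernstein},
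$$
U_t^q\leq NU^{\theta-1}U_t\quad\text{in }Q_{40}\cap\{U>0\},\qquad\theta=1-(q-1)(m-1-2y)>0 .
$$
Thus (\ref{goal}) follows from (\ref{L1}). \qed

\end{document}
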